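\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\fin}{\mathrm{fin}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[Rankin--Selberg $L$-functions at special points]
{The Second Moment of Rankin--Selberg $L$-functions for
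$\mathrm{GL}(n+1)\times\mathrm{GL}(n)$ at Special Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a fixed cuspidal representation of $\GL(n+1)/\Q$ of level one.
For every $n\geq2$ we prove the Lindel\"of-on-average bound
\[
\sum_{\sigma}\sum_{j=1}^n\big|L(1/2+it_j(\sigma),\pi\times\sigma)\big|^2
\ll_{\pi,\varepsilon}\big(q^nT^{\frac{n(n+1)}{2}-1}\big)^{1+\varepsilon},
\]
where $\sigma$ runs over the Maass newforms on $\GL(n)$ of conductor $q$ whose
spectral parameters $t_j(\sigma)$ have size at most $T$. The case $n=2$, $q=1$
is a theorem of Young. The bound is a special case of a second moment estimate
in which the $n$ archimedean parameters have arbitrary and independent sizes.
This estimate also gives the Lindel\"of hypothesis in mean square over the
universal family of $\GL(n)$. No temperedness is assumed. The proof uses test
vectors with unequal frequencies, controlled through the Capelli determinant,
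and a count of pairs of vectors in a lattice and its dual.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper, we bound the second moment of Rankin--Selberg $L$-functions on
$\GL(n+1)\times\GL(n)$ in families where the conductor drops. The form on the
larger group is fixed, and the average is over the smaller group. We compare
two expansions of one positive integral. Its spectral side contains the moment,
and its geometric side is a lattice point count weighted by the mass of a cusp
form.

Let $n\geq2$. Fix a cuspidal representation $\pi$ of $\GL(n+1)/\Q$ that has
trivial central character and is unramified at every prime. For $q\geq1$, let
$\mathcal A(q)$ be the set of cuspidal representations $\sigma$ of $\GL(n)/\Q$
of arithmetic conductor $q$ whose central character is trivial on $\R_{>0}$.
We write
\[
\nu(\sigma)=(\nu_1,\ldots,\nu_n)\in\mathbb C^n,\qquad \nu_1+\cdots+\nu_n=0,
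\]
for the infinitesimal character of $\sigma_\infty$, which is defined up to
order. We say that $\sigma$ is \emph{of Maass type} if $\sigma_\infty$ is
induced from characters $\sgn^{\epsilon_j}|\cdot|^{\nu_j}$ of the diagonal
torus. In that case $|\operatorname{Re}\nu_j|<1/2$. The symbol
$L(s,\pi\times\sigma)$ stands for the product over the finite places. It is an
entire function.

\subsection{The Second Moment at Special Points}

The \emph{special points} of a representation $\sigma$ of Maass type are
\[
1/2+it_j(\sigma),\qquad t_j(\sigma):=-\operatorname{Im}\nu_j,\quad 1\leq j\leq n.
\]
Suppose that the parameters of $\sigma$ have size $T$. At a special point,
$n+1$ of the gamma factors of $L(s,\pi\times\sigma)$ have bounded argument, and
the archimedean conductor falls from $T^{n(n+1)}$ to $T^{n^2-1}$.

For $n=2$ these points are zeros of the Selberg zeta function, and they occur in
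the Phillips--Sarnak theory of deformations of cusp forms. Mean values at them
were studied by Deshouillers--Iwaniec \cite{DI86} and Luo \cite{Luo95}.
Answering a question of Venkatesh, Young \cite{You13} proved that
\begin{equation}\label{young}
\sum_{t_j\leq T}|L(1/2+it_j,\pi\times u_j)|^2\ll_{\pi,\varepsilon}T^{2+\varepsilon},
\end{equation}
where $\pi$ is on $\GL(3)$ and $u_j$ runs over the Hecke--Maass forms for
$\mathrm{SL}_2(\Z)$. Luo's large sieve inequality gives only
$T^{9/4+\varepsilon}$ here, and Young obtains the remaining saving from the
Voronoi formula for $\pi$. Qi \cite{Qi25} extended \eqref{young} to short
intervals. Chandee--Li \cite{CL20} treated $\GL(4)\times\GL(2)$; see also
\cite{QQ25}, and \cite{SP} for $\GL(d)\times\GL(2)$. In all of these works the
family lies on $\GL(2)$.

Our first result proves the analogue of \eqref{young} for families of
arbitrary rank, uniformly in the level.

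\begin{thmx}\label{A}
Let $n\geq2$ and $q,T\geq1$. Let $\mathcal M(q,T)$ be the set of
$\sigma\in\mathcal A(q)$ of Maass type with $\max_j|\nu_j|\leq T$. Then
\begin{equation}\label{eqA}
\sum_{\sigma\in\mathcal M(q,T)}\sum_{j=1}^n
\big|L(1/2+it_j(\sigma),\pi\times\sigma)\big|^2
\ll_{\pi,\varepsilon}\big(q^nT^{\frac{n(n+1)}{2}-1}\big)^{1+\varepsilon}.
\end{equation}
\end{thmx}

\begin{remark}
The Weyl law \cite{LV07} gives $|\mathcal M(1,T)|\gg T^{n(n+1)/2-1}$ for large
$T$. Hence \eqref{eqA} has the strength of the Lindel\"of hypothesis on
average. We know of no earlier bound of this strength at the special points for
any $n\geq3$.
\end{remark}

\subsection{Arbitrary Conductor Drop}

Let $\bT=(T_1,\ldots,T_n)$ with $1\leq T_1\leq\cdots\leq T_n$, and put
\begin{equation}\label{V}
V:=T_1T_2^2\cdots T_n^n.
\end{equation}
Up to constants, $V$ is the Plancherel volume of the box $|\nu_j|\leq T_j$ in
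the tempered dual of $\GL_n(\R)$. For $\sigma\in\mathcal A(q)$, let
$I(\sigma,\bT)$ be the set of $t\in\R$ such that, for some ordering of
$\nu(\sigma)$,
\[
|\nu_j+it|\leq T_j,\qquad 1\leq j\leq n.
\]
Theorem \ref{A} is a consequence of the case $\bT=(1,2T,\ldots,2T)$ of the next
result.

\begin{thmx}\label{B}
Let $n\geq2$. For all $q\geq1$ and all $\bT$ as above,
\begin{equation}\label{eqB}
\sum_{\sigma\in\mathcal A(q)}\int_{I(\sigma,\bT)}
|L(1/2+it,\pi\times\sigma)|^2\,dt\ll_{\pi,\varepsilon}(q^nV)^{1+\varepsilon}.
\end{equation}
The same bound holds if the integral is replaced by the supremum over
$t\in I(\sigma,\bT)$, taken to be zero when this set is empty.
\end{thmx}

For $n=2$, $q=1$ and $T_1=T_2$, the estimate \eqref{eqB} recovers the
integrated second moment of Young \cite{You11}. Since Theorem \ref{B} places no
restriction on the shape of $\bT$, it can be summed over all representations of
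bounded analytic conductor.

\begin{cor}[The universal family]\label{cor}
For $\sigma\in\mathcal A(q)$ put $C(\sigma):=q\prod_j(1+|\nu_j|)$. Then, for
$X\geq1$,
\[
\sum_{C(\sigma)\leq X}|L(1/2,\pi\times\sigma)|^2\ll_{\pi,\varepsilon}X^{n+1+\varepsilon}.
\]
\end{cor}

By Brumley--Mili\'cevi\'c \cite{BM24}, this sum has $\gg X^{n+1}$ terms for
large $X$.

\begin{remark}
Sharp second moment estimates in arbitrary rank are known for
$\GL(n)\times\GL(n)$; see \cite{Blo12,Jan22,DJN26}. For Gan--Gross--Prasad
pairs with compact quotient, Nelson--Venkatesh \cite{NV21} obtained an
asymptotic formula for the average over the smaller group, in a range without
conductor drop. In our setting the quotients are noncompact and the conductor
may drop.
\end{remark}

\subsection{Discussion of the Proofs}

\subsubsection{The compact model}
Let $G=\GL(n+1)$ and $H=\GL(n)$. For $\varphi\in\pi$, Bessel's inequality and
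Rankin--Selberg theory give an inequality of the shape
\begin{equation}\label{model}
\sum_\sigma\int|L(1/2+it,\pi\times\sigma)|^2\,w_\varphi(\sigma,t)\,dt
\ll\int_{[H]}|\varphi(h)|^2\,dh,
\end{equation}
where $w_\varphi\geq0$ is essentially a product of local factors. Now average
\eqref{model} over the translates of $\varphi$ by a ball in $G$. If $[H]$ were
compact, the right side would become $O(\|\varphi\|^2)$. This is the thickening
argument of Bernstein--Reznikov \cite{BR04}, which Frahm--Su \cite{FS17} applied
to $\GL(3)\times\GL(2)$. To obtain Theorem \ref{B} from it, we have to solve
one local and one global problem.

\subsubsection{Unequal frequencies}
The averaged weight must be at least $(q^nV)^{-1-\varepsilon}$ at \emph{every}
point of the box, including the nontempered points. We take a bump function in
the Kirillov model of $\pi_\infty$, placed so that the $j$-th simple root acts
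with frequency $T_j$. On such vectors the Capelli determinant reduces to a
Hessenberg determinant. When the frequencies increase, the resulting triangular
system has a solution with bounded coefficients; see Proposition
\ref{capelli}.

We apply this proposition twice. For $\pi_\infty$, it shows that the test
vector varies slowly in the directions transversal to the mirabolic subgroup.
For $\sigma_\infty$, it gives the lower bound for the weight. The use of the
center of the enveloping algebra to describe the Lie algebra action in the
Kirillov model goes back to Jacquet \cite{Jac10}. Nelson \cite[Part 3]{Nel21}
made it quantitative for frequencies of one common size.

\subsubsection{The cusp}
Since $[H]$ is noncompact, its thickening overlaps itself without bound. At a
unimodular lattice $\Lambda$, the number of overlaps is at most the number of
nonzero pairs $(\xi,\eta)\in\Lambda\times\Lambda^*$ with $|\xi||\eta|\ll1$. Up
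to a logarithm, this number is $O(\ell^{-n-1})$, where $\ell$ is the length of
the shortest nonzero vector in $\Lambda$ or $\Lambda^*$. The exponent $n+1$
corresponds exactly to the edge of convergence of $L(s,\pi\times\widetilde\pi)$.
The overlaps therefore cost only $(qV)^\varepsilon$. Rankin--Selberg unfolding
for a form and for its inverse transpose was used in a similar way, to control
mass in Siegel sets, in \cite{Nel21} and \cite[\S4]{Yan23}.

\subsection{Outline of the Paper}
In \S\ref{sec2} we construct the test vector and estimate its derivatives. In
\S\ref{sec3} we bound the moment by an integral $\mathcal J(s)$; see
Proposition \ref{spec}. In \S\ref{sec4} we bound $\mathcal J(s)$; see
Proposition \ref{geo}. The main results follow in \S\ref{sec5}.

\subsection{Further Directions}
We do not prove the analogue of \cite{CL20} for $\GL(n+2)\times\GL(n)$. Lemma
\ref{cusp} uses the cuspidality of $\pi$, so we also do not obtain the analogue
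of the sixth moment bound in \cite{You13}. Our families are too large to give
subconvexity for an individual $L$-value.

\subsection{Notation}
Put $N=n+1$. We embed $\GL_{m-1}$ in $\GL_m$ by $h\mapsto\diag(h,1)$, and write
$[H]=H(\Q)\backslash H(\A)$. The row vector $(0,\ldots,0,1)$ is denoted by
$\ee$, its length being clear from the context. For a column $x$ and a row $u$
of length $n$, set
\[
\nn(x)=\begin{pmatrix}I_n&x\\&1\end{pmatrix},\qquad
\overline{\nn}(u)=\begin{pmatrix}I_n&\\u&1\end{pmatrix}.
\]
The elements $h\nn(x)$ form the mirabolic subgroup $P$ of $G$, with left Haar
measure $dh\,dx$. The matrices $E_{ij}$ are the standard basis of
$\mathfrak{gl}_m$.

Let $\psi$ be the standard character of $\Q\backslash\A$, with
$\psi_\infty(x)=e^{2\pi ix}$. We use the same letter for the associated generic
character of the upper unipotent group $U_m\subset\GL_m$. At each prime, the
groups $\GL_m(\Z_p)$ and $U_m(\Z_p)$ have volume one.

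Let $B_m\subset\GL_m(\R)$ be the group of \emph{lower} triangular matrices with
positive diagonal. It is open in $U_m(\R)\backslash\GL_m(\R)$. We normalize the
invariant measure on this quotient so that it restricts to the right Haar
measure
\[
db=\prod_jb_{jj}^{-(m+1-j)}\prod_{i\geq j}db_{ij}.
\]
For a positive diagonal matrix $y$, put $\delta_m(y)=\prod_{i<j\leq m}y_i/y_j$.
Then
\[
\int_{B_m}F(b)\,db=\delta_m(y)^{-1}\int_{B_m}F(yb)\,db.
\]

Outside \S\ref{kir}, implied constants may depend on $\pi$ and on the small
parameters $\varepsilon,\kappa,\theta$. The letter $c$ denotes a positive
constant that depends only on $\pi$ and may change from line to line.

\section{Construction of Test Vectors}\label{sec2}

\subsection{Derivatives in the Kirillov Model}\label{kir}
Let $m\geq2$, and let $\tau$ be a generic irreducible unitary representation of
$\GL_m(\R)$. Let $\mathcal W(\tau)$ be its smooth Whittaker model with respect
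to $\psi_\infty^{\pm1}$. We need two standard facts.
\begin{enumerate}
\item The norm defined by
$\|W\|^2=\int_{U_{m-1}(\R)\backslash\GL_{m-1}(\R)}|W(h)|^2dh$ is finite,
positive definite and $\GL_m(\R)$-invariant \cite{JS81,Bar03}. In particular,
$W$ is determined by its restriction to $\GL_{m-1}(\R)$.
\item Every smooth $(U_{m-1}(\R),\psi_\infty^{\pm1})$-equivariant function on
$\GL_{m-1}(\R)$ with compact support modulo $U_{m-1}(\R)$ is such a restriction
\cite[Proposition 5]{Jac10}.
\end{enumerate}

Fix \emph{frequencies} $1\leq a_1\leq\cdots\leq a_{m-1}$, and put
\[
y_p=a_p\cdots a_{m-1}\quad(1\leq p\leq m),\qquad y=\diag(y_1,\ldots,y_{m-1}).
\]
Thus $y_m=1$. For $f\in C_c^\infty(B_{m-1})$, let $W_f\in\mathcal W(\tau)$ be
the vector whose restriction to $\GL_{m-1}(\R)$ is supported in
$U_{m-1}(\R)yB_{m-1}$ and satisfies
\begin{equation}\label{Wf}
W_f(yb)=\delta_{m-1}(y)^{1/2}f(b),\qquad b\in B_{m-1}.
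\end{equation}
Then $\|W_f\|=\|f\|_{L^2(B_{m-1})}$. We write $S_k$ for the $k$-th elementary
symmetric polynomial.

\begin{prop}\label{capelli}
Let $A\geq1$, and suppose that the infinitesimal character $\nu$ of $\tau$
satisfies
\begin{equation}\label{hyp}
|S_k(\nu)|\leq Ay_{m+1-k},\qquad 1\leq k\leq m.
\end{equation}
There is a finite set $\mathcal D$ of differential operators on $B_{m-1}$ with
smooth coefficients, depending only on $m$, such that for all $i,j$ and $f$,
\[
\tau(E_{ij})W_f=\sum_{D\in\mathcal D}c_{ij,D}\,W_{Df},\qquad
c_{ij,D}\ll_m\begin{cases}A,& i=m,\\ a_{m-1},& i<m.\end{cases}
\]
The scalars $c_{ij,D}$ do not depend on $f$.
\end{prop}

\begin{proof}
For $g\in\GL_m(\R)$ put $w(g)=\delta_{m-1}(y)^{-1/2}W_f(yg)$. Define
\[
(D_{ij}F)(g)=\frac{d}{dx}F(\exp(xE_{ji})g)\Big|_{x=0}.
\]
The operators $D_{ij}$ satisfy the same commutation relations as the $E_{ij}$.
By the equivariance of $W_f$,
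\begin{equation}\label{lower}
D_{j+1,j}w=\alpha_jw,\quad\alpha_j:=\pm2\pi i\,a_j,\qquad\text{and}\qquad
D_{ij}w=0\quad(i>j+1).
\end{equation}

\emph{Step 1: the Capelli identity.}
Let $X$ be a variable, and put $M_{ij}=D_{ij}$ for $i\neq j$ and
$M_{ii}=D_{ii}+X+i-1$. The row determinant of $(M_{ij})$ is the Capelli element.
It is central, with Harish-Chandra image
\[
Q(X)=\prod_{j=1}^m\Big(X+\frac{m-1}{2}+\nu_j\Big);
\]
see \cite{HU91}. A central element is fixed by transposition, and it defines the
same differential operator from the left as from the right. Hence
\begin{equation}\label{cap}
\sum_{\omega\in\mathfrak S_m}\sgn(\omega)\,
M_{1,\omega(1)}\cdots M_{m,\omega(m)}\,w=Q(X)w.
\end{equation}

If $j<i<k\leq l$, then $D_{ij}$ commutes with $M_{kl}$. Working from right to
left in \eqref{cap}, we may therefore replace each entry below the diagonal by
its scalar from \eqref{lower}. Only permutations with $\omega(i)\geq i-1$ for
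all $i$ survive. They correspond to the partitions of $\{1,\ldots,m\}$ into
intervals. So \eqref{cap} reads $\Delta_m(X)w=Q(X)w$, where $\Delta_0=1$ and
\[
\Delta_k(X)=\sum\prod_{[p,l]}(-\alpha_p)\cdots(-\alpha_{l-1})M_{pl}.
\]
Here the sum is over the partitions of $\{1,\ldots,k\}$ into intervals $[p,l]$,
and the factors are taken in increasing order. Put
$\beta_p=(-\alpha_p)\cdots(-\alpha_{m-1})$, so that $|\beta_p|\asymp y_p$.
Separating the last interval gives
\begin{equation}\label{system}
\sum_{p=1}^m\beta_p\,\Delta_{p-1}(X)D_{pm}w
=\big(Q(X)-(X+m-1)\Delta_{m-1}(X)\big)w.
\end{equation}

\emph{Step 2: solving the system.}
Say that an operator is $\mathcal O(Y)$ if it is a linear combination of words
of length $O_m(1)$ in the $D_{pl}$, $p\leq l<m$, with coefficients $O_m(Y)$.
These vector fields are tangent to $\GL_{m-1}(\R)$ and to $B_{m-1}$.

For $k<m$, write $\Delta_k(X)=\sum_r\Delta_{k,r}X^r$. Then $\Delta_{k,k}=1$.
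Let $r<k$. A term of $\Delta_{k,r}$ takes its $r$ factors $X$ from intervals of
length one. The other $k-r$ indices are covered by at least one interval. The
term thus contains at most $k-r-1$ of the numbers
$\alpha_1,\ldots,\alpha_{k-1}$, each at most once. Since the frequencies
increase,
\begin{equation}\label{size}
\Delta_{k,r}=\mathcal O(a_{r+1}\cdots a_{k-1}),\qquad 0\leq r<k<m.
\end{equation}

Now compare the coefficients of $X^{p-1}$ in \eqref{system}, for $1\leq p\leq m$.
The coefficient in $Q(X)$ is $O_m(Ay_p)$ by \eqref{hyp}. The coefficient in
$(X+m-1)\Delta_{m-1}(X)$ is $\mathcal O(y_p)$ by \eqref{size}, because
$a_{p-1}\cdots a_{m-2}\leq a_p\cdots a_{m-1}$ for $p\geq2$. For $l>p$ we have
\[
\beta_l\,\Delta_{l-1,p-1}=\mathcal O(y_l\,a_p\cdots a_{l-2})=\mathcal O(y_p).
\]
Dividing by $\beta_p$, we obtain
\[
D_{pm}w=\mathcal O(A)w+\sum_{l>p}\mathcal O(1)D_{lm}w.
\]
By downward induction on $p$, it follows that
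\begin{equation}\label{solved}
D_{pm}w=\mathcal O(A)w\quad\text{on }\GL_m(\R),\qquad 1\leq p\leq m.
\end{equation}

\emph{Step 3: right derivatives.}
At $h\in\GL_{m-1}(\R)$, the right derivative along $E_{ij}$ is the left
derivative along $hE_{ij}h^{-1}$. It equals
\[
\sum_{k,p}h_{ki}\,(h^{-1})_{jp}\,(D_{pk}w)(h).
\]
If $i=m$, only $k=m$ occurs, and we use \eqref{solved}. If $i<m$, only $k<m$
occurs. Then $D_{pk}$ is tangent to $B_{m-1}$ when $p\leq k$, and it acts on $w$
by a scalar $O(a_{m-1})$ when $p>k$. In both cases the derivative is obtained
from the restriction of $w$ to $\GL_{m-1}(\R)$ by a differential operator on
that group, so its support there does not grow. Restricting to $B_{m-1}$ gives
the stated formula.
\end{proof}

\subsection{The Global Test Vector}\label{global}
Fix $q$ and $\bT$. Each $b\in B_n$ factors uniquely as $b=b'r$. Here
$b'\in B_{n-1}$, and $r$ agrees with the identity matrix outside its last row
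$(r_1,\ldots,r_n)$, where $r_n>0$. We identify $r$ with that row. In these
coordinates
\begin{equation}\label{measure}
db=(\det b')^{-1}\,db'\cdot r_n^{-1}\,dr.
\end{equation}
Choose nonzero real functions $f_1\in C_c^\infty(B_{n-1})$ and
$f_2\in C_c^\infty(\R^{n-1}\times\R_{>0})$, depending only on $n$, and set
$f(b'r)=f_1(b')f_2(r)$. Let
\[
W_\infty:=W_f\in\mathcal W(\pi_\infty)
\]
be defined by \eqref{Wf} with $m=N$, character $\psi_\infty$, and $a_j=T_j$.
For these frequencies, $\det y=V$.

Let $\mathcal S_d(v)$ be the sum of the norms of the derivatives of $v$ along
the words of length at most $d$ in the $E_{ij}$. For
$J\subseteq\{1,\ldots,n\}$, put $W_J=\prod_{j\in J}\pi_\infty(E_{Nj})W_\infty$.
Since $\pi$ is fixed, \eqref{hyp} holds with $A\ll1$. Repeated application of
Proposition \ref{capelli} gives
\begin{equation}\label{sob}
\|W_J\|\ll1,\qquad\mathcal S_d(W_J)\ll_dT_n^d.
\end{equation}

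Let $W^\circ$ be the spherical Whittaker function of $\pi_\fin$ with
$W^\circ(1)=1$, and let $z_q=\diag(qI_n,1)\in G(\A_\fin)$. For
$v\in\mathcal W(\pi_\infty)$, let $\varphi_v\in\pi$ be the cusp form with
Whittaker function
\[
g\longmapsto v(g_\infty)\,W^\circ(g_\fin z_q).
\]
It is right invariant under $G(\Z_p)$ for $p\nmid q$. It is also right
invariant under $\overline{\nn}(\widehat\Z^n)$, because
$z_q^{-1}\overline{\nn}(u)z_q=\overline{\nn}(qu)$. Our test vector is
$\varphi:=\varphi_{W_\infty}$.

\section{The Spectral Side}\label{sec3}

Let $C_0=C_0(n)$ be the constant in Lemma \ref{arch} below, and put
\[
\Omega=\{x\in\R^n:|x|\leq C_0\}\times\widehat\Z^n\subset\A^n.
\]
For real $s$, define
\begin{equation}\label{J}
\mathcal J(s):=\int_{[H]}\int_\Omega|\varphi(h\nn(x))|^2\,|\det h|^{2s}\,dx\,dh.
\end{equation}
This section proves the following inequality.

\begin{prop}\label{spec}
Let $0<\kappa<1/3$ and $-\kappa\leq s\leq\kappa$. Then
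\[
\sum_{\sigma\in\mathcal A(q)}\int_{I(\sigma,\bT)}
|L(1/2+s+it,\pi\times\sigma)|^2\,dt\ll(q^nV)^{1+3\kappa}\mathcal J(s).
\]
\end{prop}

\subsection{The Archimedean Period}
Let $\tau$ be a generic irreducible unitary representation of $\GL_n(\R)$, in
its $\overline\psi_\infty$-Whittaker model. For $x\in\R^n$ set
\[
Z_\tau(s,x):=\sup_{\substack{W'\in\mathcal W(\tau)\\ \|W'\|=1}}
\bigg|\int_{U_n(\R)\backslash\GL_n(\R)}
W_\infty(h\nn(x))W'(h)|\det h|^s\,dh\bigg|.
\]
The integrand has compact support.

\begin{lemma}\label{arch}
There is a constant $C_0=C_0(n)$ with the following property. If the
infinitesimal character $\nu$ of $\tau$ can be ordered so that $|\nu_j|\leq T_j$
for all $j$, then
\[
\int_{|x|\leq C_0}Z_\tau(s,x)^2\,dx\gg_nV^{2s-1},\qquad -1\leq s\leq1.
\]
\end{lemma}

\begin{proof}
Write $y=T_n\diag(y',1)$. Then $y'$ is the matrix attached in \S\ref{kir} to
$m=n$ and the frequencies $T_1,\ldots,T_{n-1}$. Moreover,
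\[
\delta_n(y)=\delta_{n-1}(y')\det y',\qquad T_n^n\det y'=V.
\]
Let $z\in\mathcal W(\tau)$ be the vector \eqref{Wf} attached to these
frequencies and to the function $f_1\cdot\det^{s-1}$. We have
\[
|S_k(\nu)|\leq2^nT_{n+1-k}\cdots T_n=2^nT_n\,y'_{n+1-k}.
\]
Hence Proposition \ref{capelli} applies to $\tau$ with $A=2^nT_n$, and
\begin{equation}\label{zbound}
\|z\|\asymp_n1,\qquad\|\tau(E_{nj})z\|\ll_nT_n\quad(1\leq j\leq n).
\end{equation}
Consider the smooth, compactly supported, vector-valued function
\[
\Psi(r)=f_2(r)\,r_n^{s-1}\,\tau(r^{-1})z,\qquad r\in\R^n.
\]

We have $W_\infty(h\nn(x))=\psi_\infty(\ee hx)W_\infty(h)$. Substitute $h=yb'r$,
so that $\ee h=T_nr$, and use \eqref{measure}. After multiplication by
$\delta_{n-1}(y')^{-1/2}$, the integral over $b'$ is
$\langle\tau(r)W',z\rangle$. The integral defining $Z_\tau(s,x)$ therefore
equals
\[
\omega_\tau(T_n)\,V^s(\det y')^{-1/2}
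\int_{\R^n}\psi_\infty(T_nrx)\,\langle W',\Psi(r)\rangle\,dr,
\]
where $\omega_\tau$ is the central character. Taking the supremum over $W'$
gives
\[
Z_\tau(s,x)=V^s(\det y')^{-1/2}\|\widehat\Psi(T_nx)\|.
\]
Consequently,
\begin{equation}\label{planch}
\int_{|x|\leq C_0}Z_\tau(s,x)^2\,dx
=V^{2s-1}\int_{|x|\leq C_0T_n}\|\widehat\Psi(x)\|^2\,dx.
\end{equation}

Since $\tau$ is unitary, $\|\Psi\|_{L^2}\asymp_n1$. Furthermore,
\[
\frac{\partial}{\partial r_j}\tau(r^{-1})z
=-\sum_{p=1}^n(r^{-1})_{jp}\,\tau(r^{-1})\tau(E_{np})z.
\]
So \eqref{zbound} gives $\|\nabla\Psi\|_{L^2}\ll_nT_n$. By Plancherel's theorem,
the integral of $\|\widehat\Psi\|^2$ over $\R^n$ is $\gg_n1$, while the integral
over $|x|>C_0T_n$ is $O_n(C_0^{-2})$. The lemma follows from \eqref{planch} once
$C_0$ is large enough.
\end{proof}

\subsection{The Finite Periods}
We detect the level by averaging unipotent translates, as in \cite{BKL20}. For a
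primitive row vector $\rho\in(\Z/q\Z)^n$, put
\[
\varphi_\rho(g)=\int_{\widehat\Z^n}\varphi(g\nn(x))\,\psi_\fin(-\rho x/q)\,dx.
\]
Let $\phi_n(q)\leq q^n$ be the number of such $\rho$. Bessel's inequality on
$\widehat\Z^n$ gives
\begin{equation}\label{bessel}
\sum_\rho|\varphi_\rho(g)|^2\leq\int_{\widehat\Z^n}|\varphi(g\nn(x))|^2\,dx.
\end{equation}

Let $\sigma\in\mathcal A(q)$, and let $W^{\mathrm{new}}$ be the newvector of
$\sigma_\fin$ in the $\overline\psi_\fin$-Whittaker model, with
$W^{\mathrm{new}}(1)=1$. Choose $k_\rho\in H(\widehat\Z)$ with
$\ee k_\rho\equiv\rho\pmod q$. For $W'\in\mathcal W(\sigma_\infty)$, let
$\varphi'\in\sigma$ be the cusp form with Whittaker function
$W'\otimes\sigma_\fin(k_\rho^{-1})W^{\mathrm{new}}$.

\begin{lemma}\label{finite}
Suppose that $t\in I(\sigma,\bT)$. For $s\in\R$ and $x\in\R^n$,
\begin{multline}\label{period}
\bigg|\int_{[H]}\varphi_\rho(h\nn(x))\varphi'(h)|\det h|^{s+it}dh\bigg|\\
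\asymp\frac{q^{ns}\,|L(1/2+s+it,\pi\times\sigma)|}{\phi_n(q)}
\bigg|\int W_\infty(h\nn(x))W'(h)|\det h|^{s+it}dh\bigg|,
\end{multline}
where the last integral is over $U_n(\R)\backslash\GL_n(\R)$. Moreover,
\begin{equation}\label{norm}
\int_{\R_{>0}\backslash[H]}|\varphi'(h)|^2\,dh\ll(qV)^\varepsilon\|W'\|^2.
\end{equation}
\end{lemma}

\begin{proof}
We recall the formula of Miyauchi \cite[Theorem 4.1]{Miy14}. For $p\mid q$,
write $L(w,\sigma_p)=\prod_{i=1}^{n-1}(1-\gamma_ip^{-w})^{-1}$, where some
$\gamma_i$ may vanish. Let
$p^\lambda=\diag(p^{\lambda_1},\ldots,p^{\lambda_{n-1}},1)$. If
$\lambda_1\geq\cdots\geq\lambda_{n-1}\geq0$, then $W_p^{\mathrm{new}}(p^\lambda)$
is the Schur polynomial $\mathrm s_\lambda(\gamma)$ times the square root of the
modular character at $p^\lambda$. Otherwise it is zero.

The integral
$\int_{[H]}\varphi_\rho(h\nn(x))\varphi'(h)|\det h|^w\,dh$ is entire in $w$. For
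large $\operatorname{Re}w$ it unfolds to a product of Whittaker integrals
\cite{Cog04}. If $W^\circ(hz_q)\neq0$, then $q\,\ee h\in\widehat\Z^n$. Hence the
finite part of the Whittaker function of $\varphi_\rho$, restricted to $H$, is
\[
W^\circ(hz_q)\,\mathbf 1_{q\,\ee h\equiv\rho\ (\mathrm{mod}\ q)}.
\]
Substitute $h\mapsto hz_q^{-1}k_\rho$. Up to a constant of modulus one, the
finite integral becomes
\[
q^{nw}\int_{U_n(\A_\fin)\backslash H(\A_\fin)}
W^\circ(h)W^{\mathrm{new}}(h)\,
\mathbf 1_{\ee h\equiv\ee\ (\mathrm{mod}\ q)}\,|\det h|^w\,dh.
\]
The factor at $p\nmid q$ is $L(1/2+w,\pi_p\times\sigma_p)$. At $p\mid q$, the
congruence restricts $h$ to the cosets $U_n(\Q_p)p^\lambda K_p$, where $K_p$ is
the stabilizer of $\ee$ modulo $q$ in $H(\Z_p)$. Let $\gamma'$ denote the Satake
parameters of $\pi_p$. Shintani's formula, Miyauchi's formula and the Cauchy
identity show that the local factor is
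\[
\operatorname{Vol}(K_p)\sum_\lambda\mathrm s_\lambda(\gamma')\,
\mathrm s_\lambda(\gamma)\,p^{-(1/2+w)|\lambda|}
=\operatorname{Vol}(K_p)\,L(1/2+w,\pi_p\times\sigma_p).
\]
The product of these volumes is $1/\phi_n(q)$. The archimedean integral is
entire, so \eqref{period} follows by analytic continuation.

By Rankin--Selberg theory \cite[\S4]{JS81}, the left side of \eqref{norm} is
\[
\ll_n\|W'\|^2\,\Res_{w=1}L^{(q)}(w,\sigma\times\widetilde\sigma)
\prod_{p\mid q}\sum_\lambda|\mathrm s_\lambda(\gamma)|^2p^{-|\lambda|},
\]
where $L^{(q)}$ omits the primes dividing $q$. The inner sum equals
$\prod_{i,j}(1-\gamma_i\overline{\gamma_j}/p)^{-1}$. It is $O_n(1)$, since
$|\gamma_i|\leq p^{1/2-1/(n^2+1)}$ by \cite{MS04}. The residue is
$O(C(\sigma)^\varepsilon)$ by \cite{Li10}. Finally, $t\in I(\sigma,\bT)$ and
$\sum_j\nu_j=0$ imply $|t|\leq T_n$. Thus $C(\sigma)\ll qT_n^n\leq qV$, and
\eqref{norm} follows.
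\end{proof}

\subsection{Proof of Proposition \ref{spec}}
For $x\in\R^n$ and $t\in\R$, define a function on $\R_{>0}\backslash[H]$ by
\[
F_{\rho,x,t}(h)=\int_{\R_{>0}}\varphi_\rho(ah\nn(x))\,|\det(ah)|^{s+it}\,d^\times a,
\]
where $a$ is a scalar matrix in $H(\R)$. Let $F_{\rho,x,t}^\sigma$ be its
orthogonal projection to the space $\overline\sigma$. These spaces are mutually
orthogonal. Bessel's inequality, the Mellin--Plancherel theorem and
\eqref{bessel} give
\begin{equation}\label{upper}
\sum_{\sigma\in\mathcal A(q)}\int_\R\sum_\rho\int_{|x|\leq C_0}
\|F_{\rho,x,t}^\sigma\|^2\,dx\,dt\ll\mathcal J(s).
\end{equation}

Let $t\in I(\sigma,\bT)$ and $\tau=\sigma_\infty\otimes|\det|^{it}$. The left
side of \eqref{period} is at most $\|F_{\rho,x,t}^\sigma\|\,\|\varphi'\|$. Apply
Lemma \ref{finite} and take the supremum over $W'$ of norm one. This yields
\[
\|F_{\rho,x,t}^\sigma\|^2\gg(qV)^{-\kappa}\,\frac{q^{2ns}}{\phi_n(q)^2}\,
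|L(1/2+s+it,\pi\times\sigma)|^2\,Z_\tau(s,x)^2.
\]
The representation $\tau$ satisfies the hypothesis of Lemma \ref{arch}. Summing
over $\rho$ and integrating over $x$, we obtain
\[
\sum_\rho\int_{|x|\leq C_0}\|F_{\rho,x,t}^\sigma\|^2\,dx
\gg(qV)^{-\kappa}(q^nV)^{2s-1}\,|L(1/2+s+it,\pi\times\sigma)|^2.
\]
Inserting this into \eqref{upper} proves Proposition \ref{spec}. \qed

\section{The Geometric Side}\label{sec4}

We now bound the integral \eqref{J}.

\begin{prop}\label{geo}
Let $0<\kappa<1/3$ and $-\kappa\leq s\leq\kappa$. Then
$\mathcal J(s)\ll(qV)^{c\kappa}$.
\end{prop}

Let $\mathcal X=\PGL_N(\Z)\backslash\PGL_N(\R)$. We represent its points by
matrices $g$ with $|\det g|=1$. The columns $g^{-1}\Z^N$ and the rows $\Z^Ng$
form dual unimodular lattices $\Lambda$ and $\Lambda^*$. Let $\ell(g)$ be the
smallest length of a nonzero vector in either lattice. By Minkowski's theorem,
$\ell(g)\ll1$.

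\subsection{Counting Lattice Points}

\begin{lemma}\label{count}
For fixed $R\geq1$, the number of pairs of nonzero vectors
$(\xi,\eta)\in\Lambda\times\Lambda^*$ with $|\xi||\eta|\leq R$ is
\[
\ll_{N,R}\ell(g)^{-N}\log\big(2+\ell(g)^{-1}\big).
\]
\end{lemma}

\begin{proof}
Let $\lambda_1\leq\cdots\leq\lambda_N$ be the successive minima of $\Lambda$. We
use three classical facts \cite[Chapter VIII]{Cas59}:
\begin{itemize}
\item $\lambda_1\cdots\lambda_N\asymp1$;
\item the successive minima of $\Lambda^*$ are comparable to
$\lambda_N^{-1},\ldots,\lambda_1^{-1}$;
\item the ball of radius $r$ about the origin contains
$\ll\prod_i\max(1,r/\lambda_i)$ points of $\Lambda$.
\end{itemize}
In particular, $\ell(g)^{-1}\asymp\max(\lambda_1^{-1},\lambda_N)$.

Consider the pairs with $r\leq|\xi|<2r$. They satisfy $|\eta|\leq R/r$, and they
exist only if $\lambda_1\ll r\ll\lambda_N$. Their number is
\[
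\ll\prod_{i=1}^N\max\Big(1,\frac r{\lambda_i}\Big)\max\Big(1,\frac{\lambda_i}r\Big)
=\exp\sum_{i=1}^N|\log r-\log\lambda_i|.
\]
The last sum is a convex function of $\log r$. It therefore suffices to consider
$r=\lambda_1$ and $r=\lambda_N$. At these points the product is comparable to
$\lambda_1^{-N}$ and $\lambda_N^N$, respectively. Both are $O(\ell(g)^{-N})$.
There are $O(\log(2+\lambda_N/\lambda_1))$ dyadic values of $r$, which proves
the lemma.
\end{proof}

\subsection{The Mass in the Cusp}
For $v\in\mathcal W(\pi_\infty)$, define a function on $\mathcal X$ by
\[
\Phi_v(g)=\int_{G(\widehat\Z)}|\varphi_v(gk)|^2\,dk.
\]

\begin{lemma}\label{cusp}
There is an integer $d$, depending only on $\pi$, such that for $0<\theta<1$,
\[
\int_{\mathcal X}\Phi_v(g)\,\ell(g)^{-N(1+\theta)}\,dg
\ll q^{c\theta}\,\|v\|^{2-2\theta}\,\mathcal S_d(v)^{2\theta}.
\]
\end{lemma}

\begin{proof}
For $w>1$, let $E(g,w)=\sum_\eta|\eta|^{-Nw}$, where $\eta$ runs over the
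primitive vectors of $\Lambda^*$. Then
\begin{equation}\label{two}
\ell(g)^{-Nw}\leq E(g,w)+E({}^tg^{-1},w).
\end{equation}
Let $\Sigma$ consist of $\infty$ and the primes dividing $q$. Let $K_\Sigma$ be
the standard maximal compact subgroup of $G(\Q_\Sigma)$, and let $W_\Sigma$ be
the component at $\Sigma$ of the Whittaker function of $\varphi_v$. The
Rankin--Selberg unfolding \cite[\S4]{JS81} gives
\begin{equation}\label{RS}
\int_{\mathcal X}\Phi_v(g)E(g,w)\,dg
=c_N\,\mathcal R(w)\prod_{p\nmid q}\mathcal R_p(w).
\end{equation}
Here $c_N>0$ depends only on the measures, and
\begin{align*}
\mathcal R(w)&=\int_{K_\Sigma}\int_{U_n(\Q_\Sigma)\backslash H(\Q_\Sigma)}
|W_\Sigma(hk)|^2\,|\det h|^{w-1}\,dh\,dk,\\
\mathcal R_p(w)&=(1-p^{-Nw})\,L(w,\pi_p\times\widetilde\pi_p).
\end{align*}
The factor $\mathcal R_p(w)$ is the analogous integral for $W_p^\circ$. It is a
series in $p^{-w}$ with nonnegative coefficients and constant term $1$. The
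product $\prod_p\mathcal R_p(w)$ converges for $w>1$. Hence the product in
\eqref{RS} lies between $1$ and a constant that depends only on $\pi$ and $w$.

At $w=1$, the inner integral in $\mathcal R(w)$ is the square of a
$G(\Q_\Sigma)$-invariant norm \cite{Ber84,Bar03}. It is thus unaffected by $k$
and by $z_q$. Since $\mathcal R_p(1)\ll_n1$ by the bounds of \cite{MS04},
\begin{equation}\label{R1}
\mathcal R(1)=\|v\|^2\prod_{p\mid q}\mathcal R_p(1)\ll q^\theta\|v\|^2.
\end{equation}

At $w=2$ a crude estimate suffices. Let $\varphi_v^\circ$ be the form of level
one with Whittaker function $v\otimes W^\circ$. The rapid decay of cusp forms
gives $|\varphi_v^\circ(g)|\ll\mathcal S_d(v)\ell(g)^N$ for some $d$. For
$k\in G(\widehat\Z)$ we have $\varphi_v(gk)=\varphi_v^\circ(g')$, where the
lattice of $g'$ is homothetic to a lattice between $q\Lambda$ and $\Lambda$.
Hence $\ell(g')\leq q\,\ell(g)$, and
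\[
\Phi_v(g)\ll\mathcal S_d(v)^2\,(q\,\ell(g))^{2N}.
\]
A packing argument gives $E(g,2)\ll\ell(g)^{-2N}$. Since $\mathcal X$ has finite
volume, \eqref{RS} yields
\begin{equation}\label{R2}
\mathcal R(2)\ll q^{2N}\mathcal S_d(v)^2.
\end{equation}

By H\"older's inequality,
$\mathcal R(1+\theta)\leq\mathcal R(1)^{1-\theta}\mathcal R(2)^\theta$. Together
with \eqref{RS}, \eqref{R1} and \eqref{R2}, this bounds the contribution of the
first term in \eqref{two}.

For the second term, substitute $g\mapsto{}^tg^{-1}$. This replaces $\pi$ by
$\widetilde\pi$ and $z_q$ by $z_q^{-1}$. It preserves the Petersson norms of a
form and of its derivatives, and these are fixed multiples of the corresponding
Whittaker norms. The same argument therefore applies.
\end{proof}

\subsection{Proof of Proposition \ref{geo}}

\subsubsection{The finite places}
Let $p\mid q$. The matrices in $G(\Z_p)$ whose last diagonal entry is a unit
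form a set of measure at least $1-1/p$. This set is
$\Z_p^\times\cdot P(\Z_p)\cdot\overline{\nn}(\Z_p^n)$, and Haar measure on it is
a multiple of the product measure. By the invariance properties noted in
\S\ref{global},
\[
\int_{P(\widehat\Z)}|\varphi(gk)|^2\,dk
\leq\prod_{p\mid q}(1-1/p)^{-1}\,\Phi_{W_\infty}(g),\qquad g\in G(\R).
\]
Since $H(\A)=H(\Q)H(\R)H(\widehat\Z)$, it follows that
\begin{equation}\label{step1}
\mathcal J(s)\ll q^\kappa\int_{H(\Z)\backslash H(\R)}\int_{|x|\leq C_0}
\Phi_{W_\infty}(h\nn(x))\,|\det h|^{2s}\,dx\,dh.
\end{equation}

\subsubsection{The real place}
A smooth function $F$ on $[0,1]$ satisfies
$|F(0)|^2\ll\int_0^1(|F|^2+|F'|^2)$. Applying this in each coordinate of $u$
gives
\[
\Phi_{W_\infty}(g)\ll\sum_{J\subseteq\{1,\ldots,n\}}\int_{[0,1]^n}
\Phi_{W_J}(g\,\overline{\nn}(u))\,du.
\]
The map $(h,x,u)\mapsto g=h\nn(x)\overline{\nn}(u)$ is an open embedding into
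$\PGL_N(\R)$, and $dh\,dx\,du$ is Haar measure on its image. Suppose that
$|x|\leq C_0$ and $u\in[0,1]^n$. The group $H$ fixes both $\ee$ and ${}^t\ee$.
Hence, for some $R=R(n)$,
\[
|g^{-1}\,{}^t\ee|\cdot|\ee g|\leq R,\qquad
|\det h|\asymp|\det g|\,|\ee g|^{-N}.
\]
Both conditions are unchanged by scaling $g$. Normalizing $|\det g|=1$, we
deduce from \eqref{step1} that
\begin{equation}\label{step2}
\mathcal J(s)\ll q^\kappa\sum_J\int_{H(\Z)\backslash\PGL_N(\R)}
\Phi_{W_J}(g)\,|\ee g|^{-2Ns}\,
\mathbf 1_{|g^{-1}\,{}^t\ee|\,|\ee g|\leq R}\,dg.
\end{equation}

\subsubsection{Completion of the estimate}
A coset $\gamma\in H(\Z)\backslash\PGL_N(\Z)$ is determined by the pair
$\pm(\gamma^{-1}\,{}^t\ee,\ee\gamma)$. Folding \eqref{step2} onto $\mathcal X$
therefore gives
\[
\mathcal J(s)\ll q^\kappa\sum_J\int_{\mathcal X}\Phi_{W_J}(g)
\sum_{\substack{0\neq\xi\in\Lambda,\ 0\neq\eta\in\Lambda^*\\ |\xi||\eta|\leq R}}
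|\eta|^{-2Ns}\,dg.
\]
In the inner sum we have $\ell(g)\leq|\eta|\leq R/\ell(g)$, so
$|\eta|^{-2Ns}\ll\ell(g)^{-2N\kappa}$. By Lemma \ref{count}, the inner sum is
$O(\ell(g)^{-N(1+3\kappa)})$. We apply Lemma \ref{cusp} with $\theta=3\kappa$ and
then use \eqref{sob}. The result is
\[
\mathcal J(s)\ll q^{c\kappa}\sum_J\|W_J\|^{2-6\kappa}\mathcal S_d(W_J)^{6\kappa}
\ll(qT_n)^{c\kappa}.
\]
Since $T_n\leq V$, this proves Proposition \ref{geo}. \qed

\section{Proofs of the Main Results}\label{sec5}

\begin{proof}[Proof of Theorem \ref{B}]
Propositions \ref{spec} and \ref{geo} show that, uniformly for
$-\kappa\leq s\leq\kappa$,
\begin{equation}\label{strip}
\sum_{\sigma\in\mathcal A(q)}\int_{I(\sigma,\bT)}
|L(1/2+s+it,\pi\times\sigma)|^2\,dt\ll(q^nV)^{1+c\kappa}.
\end{equation}
Taking $s=0$ and $\kappa$ small gives \eqref{eqB}.

If $t_0\in I(\sigma,\bT)$ and $|t-t_0|\leq\kappa$, then $t\in I(\sigma,2\bT)$.
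The function $|L(w,\pi\times\sigma)|^2$ is subharmonic. Averaging it over the
disc of radius $\kappa$ about $1/2+it_0$ gives
\[
|L(1/2+it_0,\pi\times\sigma)|^2\ll\int_{-\kappa}^\kappa\int_{I(\sigma,2\bT)}
|L(1/2+s+it,\pi\times\sigma)|^2\,dt\,ds.
\]
The right side does not depend on $t_0$. We sum over $\sigma$ and apply
\eqref{strip} with $2\bT$ in place of $\bT$. This proves the bound for the
supremum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\sigma\in\mathcal M(q,T)$ and $t=t_j(\sigma)$. Then
$|\nu_j+it|=|\operatorname{Re}\nu_j|<1$, and $|\nu_k+it|\leq2T$ for all $k$.
Thus each $t_j(\sigma)$ lies in $I(\sigma,\bT)$ for $\bT=(1,2T,\ldots,2T)$. For
this choice,
\[
V=(2T)^{2+3+\cdots+n}=(2T)^{\frac{n(n+1)}2-1}.
\]
The supremum bound in Theorem \ref{B} now gives \eqref{eqA}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Order $\nu(\sigma)$ by absolute value, and let $T_j$ be the power of $2$ with
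$1+|\nu_j|\leq T_j<2(1+|\nu_j|)$. Then $0\in I(\sigma,\bT)$. If
$C(\sigma)\leq X$, there are $O((\log2X)^n)$ possible vectors $\bT$, and the
conductor of $\sigma$ satisfies $q\leq2^nX/(T_1\cdots T_n)$. By Theorem \ref{B},
each $\bT$ contributes
\[
\ll X^\varepsilon\,V\Big(\frac{X}{T_1\cdots T_n}\Big)^{n+1}\leq X^{n+1+\varepsilon}.
\]
Summing over $\bT$ completes the proof.
\end{proof}

\end{document}
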